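\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rr}{\mathbb R}
\newcommand{\sph}{\mathbb S^{d-1}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}

\title[A Weyl law for resonances]{A Weyl law for resonances\\ generated by trapped sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count scattering resonances near the real axis on a $d$-dimensional manifold which is Euclidean near infinity, making no assumption on its geodesic flow. For almost every smooth compactly supported potential $V$ and every $\gamma>0$, the number of resonances of $\Delta+V$ in $[1,r]-i[0,\gamma]$ is $d^{-1}(2\pi)^{-d}\mu_L(K)r^d+o(r^d)$, where $\mu_L(K)$ is the Liouville measure of the trapped set. The random part of $V$ can be confined to a shell far from $K$. For every potential, including $V=0$, we prove the matching upper bound, and we show that a resonance free strip with a polynomial resolvent bound forces $\mu_L(K)=0$.
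\end{abstract}

\maketitle
\addtocounter{section}{1}

By Weyl's law, the number of eigenvalues $\la_j^2\leq r^2$ of the Laplacian on a compact Riemannian manifold $M$ of dimension $d$ is
\begin{equation}\label{e:weyl}
\frac{\mu_L(S^*M)}{d(2\pi)^d}\,r^d+o(r^d).
\end{equation}
Here $\mu_L$ is the Liouville measure on the unit cotangent bundle, normalized so that $\mu_L(S^*M)=|\sph|\Vol(M)$. On a noncompact manifold the role of eigenvalues is played by \emph{resonances}, and those close to the real axis describe long lived waves. One expects these to be counted by \eqref{e:weyl} with $S^*M$ replaced by the \emph{trapped set} $K$ of the geodesic flow. This is the full dimensional case of the conjectured fractal Weyl law \cite{Sj90,Zw17}, with the constant specified.

Such a law is known when the trapped region is separated from infinity. In general, however, $K$ is a complicated closed set, and escaping trajectories may accumulate at all of its points. To our knowledge, the hypothesis $\mu_L(K)>0$ alone was not known to produce even one sequence of resonances approaching the real axis.

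In this paper we prove the expected law for every metric and almost every potential; see Theorem~\ref{t:main}. A potential is a lower order term, so the dynamics is left untouched. The argument starts from an idea of Dyatlov and Guillarmou \cite{DG}, explained in Section~\ref{s:outline}.

\smallsection{The setting}
Let $(M,g)$ be a connected complete Riemannian manifold of dimension $d\geq2$. We assume that, for some compact $M_0\subset M$, the complement $M\setminus M_0$ is isometric to $\{x\in\rr^d:|x|>r_0\}$. Increasing $r_0$, we may assume that $g$ is also Euclidean near $\{|x|=r_0\}$. Put
$$
\Omega:=\{r_0\leq|x|\leq r_0+1\},\qquad M_1:=M_0\cup\Omega .
$$
The trapped set $K\subset S^*M$ is the union of the geodesics which stay in a compact set for all $t\in\rr$. It lies over $M_0$.

Let $\Delta\geq0$ be the Laplacian and let $V\in C_0^\infty(M)$ be real. The resolvent $R_V(\la)=(\Delta+V-\la^2)^{-1}$ continues meromorphically from $\Imag\la>0$ to the half-plane $\Real\la>0$, as an operator $L^2_{\mathrm{comp}}\to L^2_{\mathrm{loc}}$ \cite[Chapter~4]{DZ}. Its poles are the resonances. We denote by $N_V(r,\gamma)$ the number of resonances in $[1,r]-i[0,\gamma]$, counted with multiplicity.

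\smallsection{Weyl law for almost every potential}
Our main result is the following.

\begin{theo}\label{t:main}
There is a compactly supported probability measure $\mathbb P$ on the space of real smooth functions supported in $\Omega$ with the following property. Let $V_0\in C^\infty(M)$ be real and supported in $M_1$. Then for $\mathbb P$-almost every $V_1$, the potential $V=V_0+V_1$ satisfies, for all $\gamma>0$,
\begin{equation}\label{e:main}
N_V(r,\gamma)=\frac{\mu_L(K)}{d(2\pi)^d}\,r^d+o(r^d),\qquad r\to\infty .
\end{equation}
\end{theo}

The measure $\mathbb P$ is the law of the explicit random series \eqref{e:series}. In the terminology of \cite{HSY}, the potentials satisfying \eqref{e:main} are prevalent among the smooth potentials supported in $M_1$. In particular they are dense. Each such potential is a fixed function, independent of the frequency.

Since $\gamma$ is arbitrary, \eqref{e:main} persists with some $\gamma=\gamma(r)\to0$. Thus if $\mu_L(K)>0$, then almost surely there are resonances converging to the real axis, and they make up all but $o(r^d)$ of the resonances in any strip.

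\smallsection{Results for a fixed potential}
We do not know whether \eqref{e:main} always holds for $V=0$. Without randomness we obtain the upper bound, and a criterion for equality.

\begin{theo}\label{t:fixed}
Let $V\in C_0^\infty(M)$ be any real potential.

1. For all $\gamma>0$, $\ \limsup_{r\to\infty}r^{-d}N_V(r,\gamma)\leq d^{-1}(2\pi)^{-d}\mu_L(K)$.

2. Let $Y>0$. Assume that for each $\chi\in C_0^\infty(M)$ there is $C$ such that $\|\chi R_V(\nu-iY)\chi\|_{L^2\to L^2}\leq\nu^C$ for all large $\nu$. Then \eqref{e:main} holds for all $\gamma\geq Y$.
\end{theo}

Consequently, a strip which is free of resonances at high frequency, and in which the resolvent is polynomially bounded, can exist only if $\mu_L(K)=0$.

\smallsection{Previous works}
Lax and Phillips \cite{LP} conjectured that trapping always produces resonances converging to the real axis. Ikawa \cite{Ik} showed that this fails for two convex obstacles, where $K$ has measure zero. Theorem~\ref{t:main} shows that in our setting the prediction is almost surely correct once $\mu_L(K)>0$.

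Upper bounds in terms of the trapped set go back to Sj\"ostrand \cite{Sj90}. Stefanov \cite{St03} obtained the constant $\mu_L(K)$ for resonances in much thinner neighborhoods of the real axis. Dyatlov and Galkowski \cite{DGa} bounded the number of resonances in strips, for arbitrary trapping, by a constant times the volume of trajectories trapped for a logarithmic time. See \cite{Cu,So} for recent upper bounds on hyperbolic surfaces.

The known lower bounds of order $r^d$ use additional structure. Accurate quasimodes give resonances by the work of Tang--Zworski \cite{TZ} and Stefanov \cite{St99}, and Popov \cite{Po} constructed such quasimodes on KAM tori. Petkov and Zworski \cite{PZ99} used positive measure families of periodic orbits. Asymptotics are known when the trapped region is isolated; see Nakamura--Stefanov--Zworski \cite{NSZ} and \cite{St03}.

Random perturbations were used to prove Weyl laws for nonselfadjoint operators by Hager--Sj\"ostrand \cite{HS} and, for multiplicative perturbations, by Sj\"ostrand \cite{Sj09}. The closest result for resonances is \cite{Sj14}. There the perturbation depends on the semiclassical parameter, the counting region is much deeper than ours, and the answer is the whole phase space volume over the support of the potential. Christiansen \cite{Ch05} used plurisubharmonicity in the potential to obtain maximal growth of the total counting function. We borrow from these papers the principle that a large determinant for one potential implies a large determinant for most potentials. From \cite{Sj09} we also take the use of the symmetry of the operator under transposition.

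\section{Outline of the proofs}\label{s:outline}

Resonances are the complex conjugates of the zeros of $\det S_V(\la)$, where $S_V$ is the scattering matrix. The argument of this determinant on the real axis obeys a Weyl law which involves the whole volume of $M_0$. By Jensen's formula, it therefore suffices to compute $\log|\det S_V(\la)|$ on a line
\begin{equation}\label{e:lambda}
\la=h^{-1}+iy,\qquad y>0\text{ fixed},\quad h\to0 .
\end{equation}
A ray which is delayed by the time $\tau$ should contribute a singular value $e^{-y\tau}$ of $S_V(\la)$. The integral of $\tau$ over all incoming rays accounts for the volume of the nontrapped trajectories. What remains is $\mu_L(K)$.

The difficulty is that a few very small singular values could change the determinant completely. They correspond to rays which do not come out by the Ehrenfest time $T\sim c\log(1/h)$, and these cannot be followed semiclassically.

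The idea of \cite{DG} is to propagate up to the Ehrenfest time, and to estimate whatever has not escaped by a Hilbert--Schmidt norm, hence by the measure of a classical set. In \cite{DG} this is a subset of $S^*M$, and it is small only if $\mu_L(K)=0$. We apply the idea on the space of \emph{incoming lines}. There the measure of the rays delayed by more than $T$ is $o(1/T)$ for \emph{every} flow, because the delay is integrable. As a result, the number of singular values below $h^{1/8}$ is
$$
o\big(h^{1-d}/\log(1/h)\big).
$$

This is exactly the gain that we need. A random potential of size $h^p$ lifts the small singular values to $h^{\cO(p)}$ on logarithmic average. Their total contribution to $\log|\det S_V|$ is then $o(h^{1-d})$. This remains true if $p\to\infty$ slowly, which allows $V$ to be smooth.

\subsection{Structure of the paper}
Section~\ref{s:prelim} reviews classical and quantum scattering. In Section~\ref{s:sv} we describe the singular values of the scattering matrix, and in Section~\ref{s:random} we control the smallest ones for a random potential. The theorems are proved in Section~\ref{s:proofs}.

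\section{Preliminaries}\label{s:prelim}

\subsection{Classical scattering}
Let $\cL=\{\ell=(\omega,\eta):\omega\in\sph,\ \eta\in\omega^\perp\}$ be the space of oriented lines, with the measure $d\ell=d\omega\,d\eta$. Let $\rho_\ell(t)\in S^*M$ be the geodesic equal to $(\eta+t\omega,\omega)$ for $t\leq-r_0$. If it escapes as $t\to+\infty$, then for unique $\tau=\tau(\ell)\in\rr$ and $\kappa(\ell)=(\omega',\eta')\in\cL$ we have
$$
\rho_\ell(t)=(\eta'+(t-\tau)\omega',\omega')\quad\text{for }t-\tau\geq r_0 .
$$
Otherwise we put $\tau(\ell)=+\infty$. The set $\{\tau<\infty\}$ is open. On it $\tau$ is smooth, $\tau\geq-2r_0$, and $\kappa$ is a diffeomorphism onto its image. If $|\eta|\geq r_0$, then $\tau=0$ and $\kappa(\ell)=\ell$. Put
$$
v_0:=|\sph|\big(\Vol(M_0)-\Vol(B(0,r_0))\big),\qquad
\Phi(t):=|\{\tau\geq t\}|,\quad t>0 .
$$
The next lemma is a form of Kac's formula \cite{Kac}.

\begin{lemm}\label{l:kac}
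The map $\kappa$ preserves $d\ell$, and its domain and image have full measure. Moreover, $\tau\in L^1(\cL)$ and
\begin{equation}\label{e:kac}
\int_{\cL}\tau\,d\ell=v_0-\mu_L(K).
\end{equation}
In particular, $\int_0^\infty\Phi\,dt<\infty$ and $\theta(T):=\sup_{t\geq T}t\Phi(t)\to0$ as $T\to\infty$.
\end{lemm}
\begin{proof}
The map $(t,\ell)\mapsto\rho_\ell(t)$ is a bijection onto the set of points escaping as $t\to-\infty$. It carries $dt\,d\ell$ to $\mu_L$, since this holds for $t\leq -r_0$ and the flow preserves $\mu_L$. The same is true of the outgoing parametrization, so $\kappa$ preserves $d\ell$.

Let $T_0(\ell)$ be the time which $\rho_\ell$ spends over $M_0$. Then $\int T_0\,d\ell\leq\mu_L(S^*M|_{M_0})<\infty$, so $\tau<\infty$ almost everywhere. By time reversal, the image of $\kappa$ has full measure, and the points trapped in only one time direction form a null set. Hence $\int T_0\,d\ell=|\sph|\Vol(M_0)-\mu_L(K)$. For $|\eta|<r_0$ we have
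$$
T_0=\tau+(r_0^2-|\eta|^2)^{1/2}+(r_0^2-|\eta'|^2)^{1/2}.
$$
The last two terms together integrate to $|\sph|\Vol(B(0,r_0))$, which gives \eqref{e:kac}. Finally, $t\Phi(t)\leq\int_{\tau\geq t}\tau\,d\ell\to0$.
\end{proof}

\subsection{Semiclassical notation}
From now on $\la$ is given by \eqref{e:lambda}, and constants may depend on $y$. We write $\|\cdot\|$, $\|\cdot\|_{\HS}$, $\|\cdot\|_{\tr}$ for the operator, Hilbert--Schmidt and trace norms, and $B^t$ for the transpose of $B$ with respect to the bilinear pairings.

We identify $\cL$ with $T^*\sph$ by $(\omega,\eta)\mapsto(\omega,-\eta)$. On $M$ and on $\sph$ we fix linear semiclassical quantizations $\Op$ which take real symbols to selfadjoint operators \cite[Chapter~14]{Zw12}. The symbols below are supported in fixed compact sets but may depend on $h$. We write $\|a\|_N$ for the $C^N$ norm, where $N$ is a large number depending only on $d$. Then $\|\Op(a)\|\leq C\|a\|_N$, the remainders in the calculus are controlled by the same norms, and on $\sph$
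\begin{equation}\label{e:hs}
\|\Op(b)\|_{\HS}^2\leq Ch^{1-d}\big(\|b\|_{L^2(\cL)}^2+h\|b\|_N^2\big).
\end{equation}

Superpositions of plane waves are given by the operator
$$
Hf(x):=(2\pi h)^{-\frac{d-1}2}\int_{\sph}e^{i\la x\cdot\omega}f(\omega)\,d\omega .
$$
For $\chi\in C_0^\infty(\rr^d)$ and every $k$, the operators $\chi H(1+h^2\Delta_{\sph})^k$ are bounded on $L^2$, uniformly in $h$ and in bounded $y$. Indeed, for $y=k=0$ this is the trace estimate for the Fourier transform on a sphere. The general case follows by expanding $e^{-yx\cdot\omega}$ in powers of $x$. The singular values of $\chi H$ therefore satisfy
\begin{equation}\label{e:H-sv}
s_j(\chi H)\leq C_k\big(1+hj^{1/(d-1)}\big)^{-k},\qquad
\|\chi H\|_{\HS}^2\leq Ch^{1-d},
\end{equation}
and the same holds for $\chi h\nabla H$.

\begin{lemm}\label{l:xray}
For $a\in C_0^\infty(T^*\rr^d)$ supported in a fixed compact set,
$$
H^*\Op(a)H=\Op(Ia)+\cO(h\|a\|_N),\qquad
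Ia(\omega,\eta):=\int_\rr a(\eta+t\omega,\omega)e^{-2yt}\,dt .
$$
\end{lemm}
\begin{proof}
The kernel of the left-hand side is
$$
(2\pi h)^{1-d}\int e^{ix\cdot(\omega'-\omega)/h}e^{-yx\cdot(\omega+\omega')}\big(a(x,\omega')+h\tilde a(x,\omega')\big)\,dx,
$$
with $\tilde a$ controlled by finitely many derivatives of $a$. Away from $\omega=\omega'$ we integrate by parts in $x$. Near $\omega=\omega'$ we write $x=\eta+t\bar\omega$, where $\bar\omega=(\omega+\omega')/|\omega+\omega'|$ and $\eta\perp\bar\omega$. The phase becomes $-\eta\cdot(\omega-\omega')$. After integration in $t$ we obtain a pseudodifferential kernel with principal symbol $Ia$.
\end{proof}

\subsection{The scattering matrix}
We allow $V$ to be complex valued, with $\supp V\subset M_1$ and $\sup|V|$ bounded by a fixed constant. Since $\Imag\la^2=2y/h$, we have $\|R_V(\la)\|\leq Ch$ for small $h$. Also $R_V^t=R_V$.

Fix $\chi\in C_0^\infty(M)$ equal to $1$ near $M_0$ and supported in the interior of $M_1$. Let $Jf(\omega)=f(-\omega)$ and $\beta=\frac i2\la^{d-2}h^{d-1}$, so that $|\beta|\asymp h$. Define
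\begin{equation}\label{e:defS}
\begin{gathered}
Q_V:=[\Delta,\chi]+(1-\chi)V,\qquad E_V:=(1-\chi)H-R_VQ_V^tH,\\
S_V:=1-\beta JH^tQ_VE_V .
\end{gathered}
\end{equation}
The coefficients of $Q_V$ are supported in $\Omega$, and $(\Delta+V-\la^2)E_V=0$.

Let $R^+$ and $R^-$ be the outgoing and incoming resolvents on $\rr^d$, continued from $\la>0$. They satisfy $R^+-R^-=\beta HJH^t$. The function $(1-\chi)E_Vf-Hf$ lies in $L^2(\rr^d)$, and applying $\Delta-\la^2$ to it gives $-Q_VE_Vf$. Therefore
\begin{equation}\label{e:inout}
E_V=H-R^+Q_VE_V=HS_V-R^-Q_VE_V\quad\text{outside }M_1 .
\end{equation}
So $S_V$ is the usual scattering matrix, normalized to be the identity on $\rr^d$.

By \eqref{e:H-sv}, on each compact subset of $M$ the operator $E_V$ has norm $\cO(1)$ and Hilbert--Schmidt norm $\cO(h^{(1-d)/2})$. Moreover,
\begin{equation}\label{e:factor}
S_V-1=B\,\mathbf 1_\Omega E_V,\qquad B:=-\beta J(Q_V^tH)^t,\qquad\|B\|\leq C .
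\end{equation}
Thus $S_V$ is bounded uniformly in $h$, and $Z_V(\la):=\det S_V(\la)$ is defined.

\begin{lemm}\label{l:var}
The operator $JS_V$ is equal to its transpose. If $V'=V+W$, then
\begin{equation}\label{e:var}
E_{V'}-E_V=-R_VWE_{V'},\qquad JS_{V'}-JS_V=-\beta E_V^tWE_{V'} .
\end{equation}
In particular, $\|S_V-S_0\|\leq Ch$ and $\|S_V-S_0\|_{\tr}\leq Ch^{2-d}$.
\end{lemm}
\begin{proof}
We have $H^tQ_VE_V=H^tQ_V(1-\chi)H-H^tQ_VR_VQ_V^tH$, and the last term is symmetric. The first term minus its transpose is $H^t[\Delta,\chi_1]H$ with $\chi_1=1-(1-\chi)^2\in C_0^\infty(\rr^d)$. This vanishes, since $\Delta H=\la^2H$.

The difference $(E_{V'}-E_V)f$ lies in $L^2$, and applying $\Delta+V-\la^2$ to it gives $-WE_{V'}f$. This proves the first formula in \eqref{e:var}. It implies
$$
H^t(Q_{V'}E_{V'}-Q_VE_V)=H^t(1-\chi-Q_VR_V)WE_{V'}=E_V^tWE_{V'},
$$
which is the second one.
\end{proof}

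Fix a real $\psi\in C_0^\infty(\cL)$ with $0\leq\psi\leq1$, equal to $1$ for $|\eta|\leq r_0+2$ and supported in $\{|\eta|<r_0+3\}$. The function $\omega\mapsto e^{\pm i\la x\cdot\omega}$ is microlocalized in $\{|\eta|\leq|x|\}$, and \eqref{e:defS} involves $H$ only for $x\in\Omega$. Hence
\begin{equation}\label{e:local}
\|(S_0-1)(1-\Op(\psi))\|_{\tr}+\|(1-\Op(\psi))(S_0-1)\|_{\tr}=\cO(h^\infty).
\end{equation}

For real $V\in C_0^\infty(M)$ we use two known facts.
\begin{enumerate}
\item[(S1)] $S_V$ is meromorphic in $\Real\la>0$ and holomorphic where in addition $\Imag\la\geq0$. It satisfies $S_V(\la)^{-1}=S_V(\bar\la)^*$. There are no resonances on the positive real axis. The zeros of $Z_V$ in the first quadrant are the conjugates of the resonances, with the same multiplicities. See \cite[Chapter~4]{DZ}, \cite{PZ99,PZ01}, and, for even $d$, \cite{CH}.
\item[(S2)] For $\nu>0$ write $Z_V(\nu)=e^{2\pi i\sigma(\nu)}$ with $\sigma$ smooth. Then $\sigma(\nu)=d^{-1}(2\pi)^{-d}v_0\nu^d+o(\nu^d)$ as $\nu\to\infty$. See \cite{Ch98}.
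\end{enumerate}
We also need a bound which is uniform down to the real axis. For real $V$ we have $\|R_V\|\leq h/(2y)$. By \eqref{e:H-sv} and \eqref{e:factor}, it follows that for $0<y\leq Y$
\begin{equation}\label{e:apriori}
\log|Z_V(\la)|\leq C\sum_js_j(S_V-1)^{1/2}\leq C_Yh^{1-d}y^{-1/2}.
\end{equation}

\section{Singular values of the scattering matrix}\label{s:sv}

Throughout this section $S:=S_0(\la)$ and $E:=E_0$.

\subsection{Propagation up to the Ehrenfest time}
The following is a version of Egorov's theorem for $S$; compare \cite{Al,In} for real $\la$. We only need a polynomially small remainder, so a single commutator suffices.

\begin{prop}\label{l:egorov}
Let $T\geq1$ and let $b\in C_0^\infty(\cL)$ be supported in $\{|\eta|\leq r_0+3,\ \tau\leq T\}$. Define $\tilde b$ by $\tilde b\circ\kappa=e^{2y\tau}b$, extended by zero. Then, with $C$ independent of $T$, $b$ and $h$,
$$
\|\Op(\tilde b)\|\leq e^{CT}\|b\|_N,\qquad
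\|S^*\Op(\tilde b)S-\Op(b)\|\leq he^{CT}\|b\|_N .
$$
\end{prop}
\begin{proof}
Let $\|f\|=1$ and $u=Ef$. Then $u$ is bounded in $L^2_{\mathrm{loc}}$ and $h^2\Delta u=(1+ihy)^2u$. A symbol $c$ vanishing on $S^*M$ is divisible by $|\xi|_g^2-1$, so $\langle\Op(c)u,u\rangle=\cO(h\|c\|_N)$. For a function $a$ on $S^*M$ we write $[a]:=\langle\Op(a)u,u\rangle$, where $a$ is extended homogeneously and cut off near $|\xi|_g=1$.

The equation for $u$ gives $\langle\frac ih[h^2\Delta,\Op(a)]u,u\rangle=4y[a]$. If $X$ is the geodesic vector field, we conclude that
\begin{equation}\label{e:transport}
[Xa-2ya]=\cO(h\|a\|_N).
\end{equation}

Put $L=r_0+4$. Take a smooth function $\alpha$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and define
$$
a(\rho_\ell(t)):=b(\ell)\,e^{2yt}\,\alpha(t+L+1)\,\alpha(\tau(\ell)+L+1-t),
$$
extended by zero. This function is smooth and supported in a compact set independent of $T$. On the relevant sets, the maps $\tau$, $\kappa^{\pm1}$ and $\rho_\ell(t)\mapsto(t,\ell)$ are read off from the geodesic flow at times $\cO(T)$. Each derivative of the flow grows at most exponentially in time. Hence any fixed number of derivatives of $a$ and $\tilde b$ is bounded by $e^{CT}\|b\|_N$.

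We have $Xa-2ya=c_--c_+$, where
$$
\begin{aligned}
c_-(\eta+t\omega,\omega)&=b(\omega,\eta)e^{2yt}\alpha'(t+L+1),\\
c_+(\eta+t\omega,\omega)&=\tilde b(\omega,\eta)e^{2yt}\alpha'(L+1-t).
\end{aligned}
$$
Thus $Ic_-=b$ and $Ic_+=\tilde b$, and $c_\pm$ is supported in $\{|x|\geq L,\ \pm x\cdot\xi\geq L\}$.

For $|x|\geq L-1$ and $x'\in\Omega$, the kernel of $R^\pm$ is $e^{\pm i\la|x-x'|}$ times a symbol of polynomial size. The function $Q_0Ef$ is supported in $\Omega$ and polynomially bounded. Therefore, in the region $|x|\geq L-1$, the function $R^\pm Q_0Ef$ is microlocalized in $\{\pm x\cdot\xi>0\}$. By \eqref{e:inout}, modulo $\cO(h^\infty)$ we have $u=Hf$ microlocally near $\supp c_-$, and $u=HSf$ microlocally near $\supp c_+$. Lemma~\ref{l:xray} now gives
$$
[c_-]=\langle\Op(b)f,f\rangle+\cO(he^{CT}\|b\|_N),\quad
[c_+]=\langle\Op(\tilde b)Sf,Sf\rangle+\cO(he^{CT}\|b\|_N).
$$
It remains to use \eqref{e:transport} and polarization.
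\end{proof}

\subsection{The Hilbert--Schmidt estimate}
Let $n(s)$ be the number of singular values of $S$ which are at most $s$.

\begin{prop}\label{l:count}
There exist $C,c,s_0>0$ such that, for small $h$ and $h^{1/8}\leq s\leq s_0$,
$$
n(s)\leq Ch^{1-d}\big(\Phi(c\log(1/s))+h^{1/2}\big).
$$
\end{prop}
\begin{proof}
Write $s=e^{-C_1T}$, where $C_1$ is a large constant. Take $\chi_2\in C_0^\infty(M;[0,1])$ equal to $1$ on $M_0\cup\{|x|\leq r_0+3\}$ and vanishing for $|x|\geq r_0+4$. Split $\psi=b+q$, where
$$
q(\ell):=\psi(\ell)\,\chi_2(\rho_\ell(T)).
$$
Both symbols have $C^N$ norm at most $e^{CT}$. A geodesic with $\ell\in\supp b$ has entered the region $M_0\cup\{|x|<r_0+3\}$ and left it by the time $T$. Hence $\tau\leq T$ on $\supp b$. On $\supp q$ we have $\tau\geq T-r_0-4$.

Let $f$ be a unit vector in the span of the singular vectors counted by $n(s)$, so that $\|Sf\|\leq s$. By \eqref{e:local}, $\|(1-\Op(\psi))f\|\leq Cs+\cO(h^\infty)$. By Proposition~\ref{l:egorov},
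$$
|\langle\Op(b)f,f\rangle|\leq e^{CT}(s^2+h).
$$
If $C_1$ is large and $s_0$ is small, we get $\langle\Op(q)f,f\rangle\geq1/2$. Summing over an orthonormal basis of this span and using \eqref{e:hs}, we find
$$
n(s)\leq4\|\Op(q)\|_{\HS}^2\leq Ch^{1-d}\big(\Phi(T-r_0-4)+he^{CT}\big).
$$
Since $e^{C_1T}\leq h^{-1/8}$, the last term is at most $h^{1/2}$ when $C_1$ is large.
\end{proof}

\subsection{The truncated determinant}
For $0<\delta<1$ put
$$
\Lambda_\delta(S):=\Tr f_\delta(S^*S-1),\qquad f_\delta(s):=\tfrac12\log\max(1+s,\delta^2).
$$
This is $\log|\det S|$ with each singular value below $\delta$ replaced by $\delta$. By Lidskii's inequality, for selfadjoint trace class operators $A,A'$ we have
\begin{equation}\label{e:lidskii}
|\Tr f_\delta(A)-\Tr f_\delta(A')|\leq\delta^{-2}\|A-A'\|_{\tr}.
\end{equation}
Define
$$
\Lambda(\la):=\Lambda_{h^{1/8}}(S_0(\la)),\qquad m:=n(2h^{1/8})+h^{3/2-d}.
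$$
By Proposition~\ref{l:count} and Lemma~\ref{l:kac}, with a new constant $c>0$,
\begin{equation}\label{e:m}
m\leq Ch^{1-d}\big(\Phi(c\log(1/h))+h^{1/2}\big),\qquad m\log(1/h)=o(h^{1-d}).
\end{equation}

\begin{prop}\label{l:det}
As $h\to0$,
\begin{equation}\label{e:Lambda}
\Lambda(\la)=-y(2\pi h)^{1-d}\big(v_0-\mu_L(K)+o(1)\big).
\end{equation}
For small $h$, uniformly in bounded complex $V$ supported in $M_1$,
\begin{equation}\label{e:twosided}
-m\big(1+\log^+\|S_V(\la)^{-1}\|\big)\leq\log|Z_V(\la)|-\Lambda(\la)\leq m .
\end{equation}
\end{prop}
\begin{proof}
Fix $\epsilon>0$. By Lemma~\ref{l:kac}, we can choose a smooth $\tilde b$, compactly supported in the image of $\kappa$, with $0\leq\tilde b\leq\psi$ and $\|\psi-\tilde b\|_{L^1}\leq\epsilon^2$. Put $b=e^{-2y\tau}\,\tilde b\circ\kappa$. By \eqref{e:local},
$$
S^*S-1=S^*\Op(\tilde b)S+S^*\Op(\psi-\tilde b)S-\Op(\psi)+\cO(h^\infty)
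$$
in trace norm. Take $\psi_1\in C_0^\infty(\cL)$ equal to $1$ near $\supp\psi$. Multiplying any of the terms on the right by $\Op(\psi_1)$ changes it by $\cO(h^\infty)$ in trace norm. Also $\|\Op(\psi_1)\|_{\tr}$ and $\|\Op(\psi_1)\|_{\HS}^2$ are $\cO(h^{1-d})$. Proposition~\ref{l:egorov} and \eqref{e:hs} therefore give
$$
\|S^*S-1-\Op(b-\psi)\|_{\tr}\leq Ch^{1-d}(\epsilon+o(1)).
$$
Next, $b-\psi-(e^{-2y\tau}-1)=e^{-2y\tau}(\tilde b-\psi)\circ\kappa$, and this has $L^1$ norm $\cO(\epsilon^2)$.

For a fixed real $c\in C_0^\infty(\cL)$ we have
$$
\Tr f_\delta(\Op(c))=(2\pi h)^{1-d}\Big(\int f_\delta(c)\,d\ell+o(1)\Big).
$$
Indeed, this holds for the powers $\Op(c)^k$, $k\geq1$, and $f_\delta(s)/s$ can be approximated uniformly by polynomials on bounded intervals. We take $c=b-\psi$, use \eqref{e:lidskii}, and let $\epsilon\to0$. For fixed $\delta$ this yields
$$
\Lambda_\delta(S)=(2\pi h)^{1-d}\Big(\int_\cL\max(-y\tau,\log\delta)\,d\ell+o(1)\Big).
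$$
On the other hand, Proposition~\ref{l:count} shows that for $\delta\leq s_0$
$$
0\leq\Lambda_\delta(S)-\Lambda(\la)=\int_{h^{1/8}}^\delta n(s)\frac{ds}s
\leq Ch^{1-d}\Big(\int_{c\log(1/\delta)}^\infty\Phi\,dt+o(1)\Big).
$$
Letting $\delta\to0$ and using Lemma~\ref{l:kac}, we obtain \eqref{e:Lambda}.

By Lemma~\ref{l:var} and \eqref{e:lidskii}, $|\Lambda_{h^{1/8}}(S_V)-\Lambda(\la)|\leq Ch^{7/4-d}\leq m$. By the same lemma, $S_V$ has at most $n(2h^{1/8})$ singular values below $h^{1/8}$. Each of them is at least $\|S_V^{-1}\|^{-1}$. This gives \eqref{e:twosided}.
\end{proof}

\section{Random potentials}\label{s:random}

\subsection{The probability measure}
Fix a nonzero $\vartheta\in C_0^\infty((-\frac12,\frac12)^d;[0,1])$. For $j\geq1$, let $I_j$ be the set of $k\in\mathbb Z^d$ such that $2^{-j}(k+[-\frac12,\frac12]^d)\subset\Omega$, and put $\vartheta_{jk}(x)=\vartheta(2^jx-k)$. With $\theta$ from Lemma~\ref{l:kac}, define
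$$
p_j:=\min\big(j,\theta(\sqrt j)^{-1/2}\big),\qquad\eps_j:=2^{-jp_j}.
$$
We let $\mathbb P$ be the law of
\begin{equation}\label{e:series}
V_1=\sum_{j\geq1}\eps_j\sum_{k\in I_j}X_{jk}\vartheta_{jk},
\end{equation}
where the $X_{jk}$ are independent and uniformly distributed on $[-1,1]$. Since $p_j\to\infty$, the series converges in $C^\infty$, uniformly in the $X_{jk}$.

Fix $V_0$ and $y$. For small $h$, define $j$ by $h^{d+2}/2<2^{-j}\leq h^{d+2}$ and put $\eps=\eps_j$. By \eqref{e:m} we have $jm\leq Ch^{1-d}(\theta(\sqrt j)+jh^{1/2})$. Hence
\begin{equation}\label{e:budget}
\eps=\cO(h^\infty),\qquad m\log(1/\eps)=o(h^{1-d}).
\end{equation}

We freeze the variables $X_{j'k}$ with $j'\neq j$. For $t\in\mathbb C^{I_j}$, let $V(t)$ be the potential $V_0+V_1$ with $\eps X_{jk}$ replaced by $t_k$. By \eqref{e:twosided}, the function
$$
F(t):=e^{-\Lambda(\la)-m}Z_{V(t)}(\la)
$$
is holomorphic on the polydisc $\{\max|t_k|<1\}$ and satisfies $|F|\leq1$. Moreover,
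\begin{equation}\label{e:D}
2\leq D(t):=2-\log|F(t)|\leq m\big(4+\log^+\|S_{V(t)}^{-1}\|\big).
\end{equation}
The constants in this section do not depend on the frozen variables. We write $|t|$ for the Euclidean norm.

\subsection{One potential with a large determinant}
We first show that a small singular value is detected by the Hessian of $\log F$.

\begin{lemm}\label{l:hessian}
If $F(t)\neq0$, then
$$
\|S_{V(t)}^{-1}\|^2\leq h^{-C}\Big(1+\sup_{|w|\leq2}\big|\partial_s^2\log F(t+sw)|_{s=0}\big|\Big).
$$
\end{lemm}
\begin{proof}
In this proof $S,E,R$ correspond to the potential $V(t)$, and $\mathsf n:=\|S^{-1}\|$. Consider
$$
G:=\beta\,\mathbf 1_\Omega E(JS)^{-1}E^t\mathbf 1_\Omega .
$$
By Lemma~\ref{l:var}, its kernel satisfies $G(x,x')=G(x',x)$. Put $W=\sum_kw_k\vartheta_{jk}$. By \eqref{e:var}, the first two derivatives of $JS$ in the direction $w$ are $-\beta E^tWE$ and $2\beta E^tWRWE$. Therefore
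\begin{equation}\label{e:second}
\partial_s^2\log F(t+sw)|_{s=0}=2\Tr(GWRW)-\iint G(x,x')^2W(x)W(x')\,dx\,dx'.
\end{equation}
For $|w|\leq2$, the first term is at most $C\|G\|_{\tr}\|R\|\leq Ch^{3-d}\mathsf n$.

We next bound $G$ from below. With $A=S-1$ we have $S^{-1}=1-A+AS^{-1}A$, and $AJ=JA^t$ by Lemma~\ref{l:var}. So \eqref{e:factor} gives
$$
AS^{-1}AJ=A(JS)^{-1}A^t=\beta^{-1}BGB^t .
$$
Hence $\mathsf n\leq C+Ch^{-1}\mathsf g$, where $\mathsf g:=\sup_{\Omega\times\Omega}|G|$. We may assume that $\mathsf n$ is large, and then $\mathsf g\geq ch\,\mathsf n$.

Interior elliptic estimates on balls of radius $h$ give $|Ef|+h|\nabla Ef|\leq Ch^{-d/2}\|f\|$ near $\Omega$. Thus the kernel of $G$ has Lipschitz constant at most $Ch^{-d}\mathsf n\leq Ch^{-d-1}\mathsf g$. By the choice of $j$, it varies by $\cO(h\mathsf g)$ over distances $\cO(2^{-j})$.

Choose $k,k'\in I_j$ such that $\supp\vartheta_{jk}\times\supp\vartheta_{jk'}$ lies within $\cO(2^{-j})$ of a point where $|G|=\mathsf g$. Then
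$$
\Big|\iint G(x,x')^2\vartheta_{jk}(x)\vartheta_{jk'}(x')\,dx\,dx'\Big|\geq c\,2^{-2jd}\mathsf g^2\geq c\,h^{2d(d+2)+2}\mathsf n^2 .
$$
By polarization, the integral in \eqref{e:second} is at least this large for one of the choices $W=\vartheta_{jk}\pm\vartheta_{jk'}$. The lemma follows.
\end{proof}

\begin{lemm}\label{l:one}
If $F(0)\neq0$, then there exists $t^0\in[-\eps,\eps]^{I_j}$ such that $-\log|F(t^0)|\leq Cm\log(1/\eps)$.
\end{lemm}
\begin{proof}
Let $t^*$ be a maximum point of the continuous function
$$
\frac1{D(t)}-\frac{4|t|^2}{\eps^2}
$$
on the complex ball $|t|\leq\eps/2$. The maximum is positive and $1/D\leq1/2$. So $t^*$ is an interior point and $F(t^*)\neq0$.

Take $|w|\leq2$ and differentiate along the real line $s\mapsto t^*+sw$. Since $(1/D)''\geq-D''/D^2$, we get
$$
\Real\partial_s^2\log F(t^*+sw)|_{s=0}\leq32\,\eps^{-2}D(t^*)^2 .
$$
Replacing $w$ by $e^{i\alpha}w$, we get the same bound for the absolute value. Lemma~\ref{l:hessian} now gives $\|S_{V(t^*)}^{-1}\|\leq h^{-C}\eps^{-1}D(t^*)$. By \eqref{e:D},
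$$
D(t^*)\leq m\big(C\log(1/\eps)+\log D(t^*)\big).
$$
Since $\log m\leq C\log(1/\eps)$, this implies $D(t^*)\leq Cm\log(1/\eps)$.

To pass to a real point, write $t^*=t'+it''$ with $t',t''$ real. The function $\zeta\mapsto\log|F(t'+\zeta t'')|$ is subharmonic and nonpositive on the half-disc $\{|\zeta|\leq2,\ \Imag\zeta\geq0\}$. The segment $[-1,1]$ has a fixed positive harmonic measure at $\zeta=i$. Hence the function is at least $-CD(t^*)$ at some $\zeta\in[-1,1]$, and we take $t^0=t'+\zeta t''$.
\end{proof}

\subsection{Most potentials have a large determinant}

\begin{prop}\label{l:most}
Fix $V_0$ and $y>0$. For $\mathbb P$-almost every $V_1$, the potential $V=V_0+V_1$ satisfies
$$
\int_r^{2r}\big|\log|Z_V(\nu+iy)|-\Lambda(\nu+iy)\big|\,d\nu=o(r^d),\qquad r\to\infty .
$$
\end{prop}
\begin{proof}
Assume first that $F(0)\neq0$. Let $t^0$ be given by Lemma~\ref{l:one}, and let $D_0=Cm\log(1/\eps)$ be the bound in that lemma. A uniformly distributed point of the cube $[-\eps,\eps]^{I_j}$ can be written as $t=t^0+s(t^1-t^0)$, with $t^1$ on the boundary of the cube and $s\in[0,1]$. Given $t^1$, the variable $s$ has density $|I_j|s^{|I_j|-1}\leq|I_j|$.

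The function $f(\zeta)=F(t^0+\zeta(t^1-t^0))$ is holomorphic and bounded by $1$ for $|\zeta|\leq\varrho:=1/(4\eps)$. Let $\zeta_i$ be its zeros in $|\zeta|<2$. Dividing by the corresponding Blaschke factors of the disc $|\zeta|<\varrho$, we get
$$
-\log|f(\zeta)|=U(\zeta)+\sum_i\Gamma_i(\zeta),\qquad
\Gamma_i(\zeta):=\log\frac{|\varrho^2-\bar\zeta_i\zeta|}{\varrho|\zeta-\zeta_i|},
$$
where $U\geq0$ is harmonic in $|\zeta|<2$. For $s\in[0,1]$, Harnack's inequality gives $U(s)\leq3U(0)$. Also $\Gamma_i(0)\geq\log(\varrho/2)$, so there are at most $D_0$ zeros $\zeta_i$. For large $\varrho$,
$$
\Gamma_i(s)\leq\log(2\varrho^2)+\log^+\frac1{\varrho|s-\zeta_i|}
\leq3\Gamma_i(0)+\log^+\frac1{\varrho|s-\zeta_i|}.
$$
The last term has expectation at most $2|I_j|/\varrho$. Since $|I_j|$ is polynomially bounded in $h^{-1}$, \eqref{e:budget} yields
\begin{equation}\label{e:tail}
\mathbb E_t\big(-\log|F(t)|-3D_0\big)_+\leq8|I_j|\eps D_0=\cO(h^\infty).
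\end{equation}

By (S1), for each $j$ and each choice of the frozen variables, the condition $F(0)\neq0$ fails only for a discrete set of $\nu=h^{-1}$. We may therefore integrate \eqref{e:tail} in the frozen variables and in $\nu$. By Fubini's theorem, almost surely
$$
\int^\infty\big(\Lambda(\nu+iy)-\log|Z_V(\nu+iy)|-3D_0\big)_+\,d\nu<\infty .
$$
Here $D_0=o(\nu^{d-1})$ by \eqref{e:budget}. Together with the upper bound in \eqref{e:twosided}, this proves the proposition.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Jensen's formula}
Let $V\in C^\infty(M)$ be real and supported in $M_1$, and let $\la_k$ be its resonances. For $\varphi\in C_0^\infty((0,\infty))$ and $Y>0$, put $\varphi_r(\nu)=\varphi(\nu/r)$ and
$$
\mathcal N_\varphi(r,Y):=\sum_k\varphi_r(\Real\la_k)\,(Y-|\Imag\la_k|)_+ .
$$

\begin{prop}\label{l:jensen}
As $r\to\infty$,
\begin{multline}\label{e:jensen}
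\mathcal N_\varphi(r,Y)=\frac{Y\mu_L(K)}{(2\pi)^d}\int\varphi_r(\nu)\nu^{d-1}\,d\nu\\
+\frac1{2\pi}\int\varphi_r(\nu)\big(\log|Z_V(\nu+iY)|-\Lambda(\nu+iY)\big)\,d\nu+o(r^d).
\end{multline}
\end{prop}
\begin{proof}
Put $z(\nu,y)=\log|Z_V(\nu+iy)|$ and $U(y)=\int\varphi_r(\nu)z(\nu,y)\,d\nu$. By (S1), (S2) and the Cauchy--Riemann equations,
\begin{equation}\label{e:initial}
U(0)=0,\qquad
U'(0)=-2\pi\int\varphi_r\sigma'\,d\nu=-\frac{v_0}{(2\pi)^{d-1}}\int\varphi_r\nu^{d-1}\,d\nu+o(r^d).
\end{equation}
By (S1) again, in the sense of distributions on $y>0$,
\begin{equation}\label{e:ode}
U''(y)=2\pi\sum_k\varphi_r(\Real\la_k)\,\delta(y-|\Imag\la_k|)-\int\varphi_r''(\nu)z(\nu,y)\,d\nu .
\end{equation}

We claim that for each compact interval $I\subset(0,\infty)$,
\begin{equation}\label{e:L1}
\int_0^Y\int_{rI}|z|\,d\nu\,dy=\cO(r^d).
\end{equation}
To see this, apply \eqref{e:ode} with a function $\varphi\geq0$ which is positive on $I$ and satisfies $\varphi''\geq-C_0\varphi$. For example, take $\varphi(\nu)=\exp(-1/((\nu-a)(b-\nu)))$ on an interval $(a,b)\supset I$ with $a>0$. By \eqref{e:apriori}, the function $z_1:=Cr^{d-1}y^{-1/2}-z$ is nonnegative on $\supp\varphi_r\times(0,Y]$. With $k^2=C_0r^{-2}$ we have $\varphi_r''z_1\geq-k^2\varphi_rz_1$. Therefore \eqref{e:ode} gives
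$$
U''-k^2U\geq-Cr^{d-2}y^{-1/2}.
$$
Together with \eqref{e:initial}, this implies $U\geq-Cr^d$ on $[0,Y]$. Combining this with \eqref{e:apriori}, we get \eqref{e:L1}.

Now let $\varphi$ be arbitrary, and integrate \eqref{e:ode} against $Y-y$ over $[0,Y]$. The last term contributes $\cO(r^{d-2})$ by \eqref{e:L1}. Hence
$$
2\pi\mathcal N_\varphi(r,Y)=U(Y)-YU'(0)+\cO(r^{d-2}).
$$
We insert \eqref{e:initial} and \eqref{e:Lambda}. The terms containing $v_0$ cancel, and \eqref{e:jensen} follows.
\end{proof}

For $\varphi\geq0$, let $N_\varphi(r,\gamma)$ be the sum of $\varphi_r(\Real\la_k)$ over the resonances with $|\Imag\la_k|\leq\gamma$. Then
\begin{equation}\label{e:sandwich}
\frac{\mathcal N_\varphi(r,Y_1)}{Y_1}\leq N_\varphi(r,\gamma)\leq\frac{\mathcal N_\varphi(r,Y_2)}{Y_2-\gamma},\qquad Y_1\leq\gamma<Y_2 .
\end{equation}
Asymptotic upper or lower bounds on $N_\varphi$ for all $\varphi\geq0$ give the corresponding bounds on $N_V(r,\gamma)$. Indeed, one approximates the indicator function of $[1/2,1]$ from above or from below and sums over dyadic intervals.

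\subsection{Proof of Theorem~\ref{t:fixed}}
We choose $r_0$ so large that $\supp V\subset M_1$. By \eqref{e:twosided} and \eqref{e:m}, for $\varphi\geq0$ the second integral in \eqref{e:jensen} is at most $o(r^d)$. Using the right inequality in \eqref{e:sandwich} and then letting $Y_2\to\infty$, we obtain part~1.

Under the assumption of part~2, the continuation of \eqref{e:defS} shows that $\|S_V(\nu-iY)\|\leq\nu^C$ for large $\nu$. By (S1), $\|S_V(\nu+iY)^{-1}\|\leq\nu^C$ as well. Then \eqref{e:twosided} and \eqref{e:m} show that the second integral in \eqref{e:jensen} is $o(r^d)$. The left inequality in \eqref{e:sandwich}, with $Y_1=Y$, gives the lower bound in \eqref{e:main} for $\gamma\geq Y$.\qed

\subsection{Proof of Theorem~\ref{t:main}}
Almost surely, the conclusion of Proposition~\ref{l:most} holds for all rational $y>0$. For such a potential, the second integral in \eqref{e:jensen} is $o(r^d)$ for all rational $Y>0$ and all $\varphi$. Given $\gamma>0$, we choose a rational $Y_1\in(0,\gamma]$. The left inequality in \eqref{e:sandwich} then gives the lower bound in \eqref{e:main}. The upper bound is part~1 of Theorem~\ref{t:fixed}.\qed

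\end{document}
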